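\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\II}{\mathbb I}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{\bf Badly Approximable Tuples of Growing Length:\\ Dirichlet's Constant is Asymptotically Sharp}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the problem of how badly $M$ real numbers can be approximated by fractions with a common denominator when $M$ is large. The problem is classical, and it also governs the choice of channels in multichannel boxcar deconvolution. By Dirichlet's theorem, the inequality $\max_i|q\beta_i-p_i|<q^{-1/M}$ always has infinitely many integer solutions.

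We prove that the constant $1$ in this inequality is asymptotically best possible as $M\to\infty$. More precisely, the simultaneous approximation constant $C_M$ satisfies $C_M\ge\exp(-cM^{4/5}\ln M)$, so that $C_M^{1/M}\to1$. Earlier lower bounds come from number fields and decay at least exponentially. The proof constructs an infinite nested sequence of nearly perfect lattice packings of cubes and converts it into a single Badly Approximable $M$-tuple.

We also find the limit of the best constant when the lower bound must hold for every denominator and the tuple must lie on a specified interval $U$. The limit equals $\min_{q\ge1}\max_{x\in U}\|qx\|>0$. This answers a question of Pensky and Sapatinas, whose bound was of the order $\exp(-6M\ln M)$.

\vspace{3mm}
{\bf Keywords}: badly approximable tuples, boxcar deconvolution, critical determinant, cube packings, Dirichlet's theorem, nested lattices

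\vspace{3mm}
{\bf AMS Subject Classification}: Primary: 11J13, 11H06, Secondary: 11H31, 11K60, 62G05
\end{abstract}

\section{Introduction}\label{sec:intro}

We consider the problem of choosing $\beta=(\beta_1,\ldots,\beta_M)\in\RR^M$ so that
$$
\|q\beta\|=\max_{1\le i\le M}\ \min_{p_i\in\ZZ}|q\beta_i-p_i|,\qquad q=1,2,\ldots,
$$
stays as large as possible, in the case when $M$ grows. By Dirichlet's theorem, $\|q\beta\|<q^{-1/M}$ for infinitely many $q$. The tuple $\beta$ is {\em Badly Approximable} (BA) if $\|q\beta\|\ge Bq^{-1/M}$ for some $B>0$ and all $q\ge1$. There are two natural ways to define the best constant, according to whether small denominators are counted. Given an interval $U=[a,b]$, $a<b$, put
\begin{equation}\label{defs}
B^*(M,U)=\sup_{\beta\in U^M}\ \inf_{q\ge1}\ q^{1/M}\|q\beta\|,\qquad
C_M=\sup_{\beta\in\RR^M}\ \liminf_{q\to\infty}\ q\,\|q\beta\|^M .
\end{equation}

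The first quantity arises in signal processing. In multichannel boxcar deconvolution, a periodic signal is observed with noise after convolution with $M$ kernels $\II(|t|<u_l)$. The $l$-th channel multiplies the $q$-th Fourier coefficient by $\sin(2\pi qu_l)/(\pi q)$. If $\beta_l=2u_l$, the largest modulus of these multipliers lies between $2\|q\beta\|/(\pi q)$ and $\|q\beta\|/q$. Johnstone \& Raimondo (2004) used this connection for $M=1$, and De Canditiis \& Pensky (2006) used it for fixed $M$. In order to let $M$ grow, Pensky \& Sapatinas (2011) gave the bound $B^*(M,U)\ge B_0\exp(-6M\ln M)$. They closed their paper by asking whether this order is the true one or whether a better construction exists.

The second quantity is the classical {\em simultaneous approximation constant}. Hurwitz's theorem states that $C_1=1/\sqrt5$, and estimates for $M\ge2$ go back to Minkowski and Furtw\"angler. To our knowledge, all previous lower bounds for $C_M$ decay at least exponentially in $M$. They therefore leave open whether Dirichlet's inequality can be strengthened to $\|q\beta\|<\theta q^{-1/M}$ with one fixed $\theta<1$ for all large $M$.

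Our aim is to find the limit of the best constant in both problems. We prove that
\begin{equation}\label{limits}
\lim_{M\to\infty}B^*(M,U)=\min_{q\ge1}\ \max_{x\in U}\|qx\|,\qquad\qquad \lim_{M\to\infty}C_M^{1/M}=1 .
\end{equation}
The first relation (Theorem \ref{th:interval}) settles the question of Pensky \& Sapatinas. The second (Theorem \ref{th:main}) is our main result, and it shows that no such $\theta$ exists.

The two relations need different methods. The first limit is at most $1/2$ and is reached by a measure argument. That argument uses the smallness of $(2B)^M$ and cannot pass $B=1/2$. For the second, the points $q\beta$, $1\le q\le Q$, have to be the centers of a packing of cubes of density $e^{-o(M)}$ in the torus, {\em simultaneously for all large} $Q$. We obtain such a $\beta$ from an explicit nested sequence of lattices defined by congruences on a planar grid.

The material is arranged in the following way. Section \ref{sec:background} reviews earlier bounds and states the results that we quote. Section \ref{sec:interval} treats $B^*(M,U)$. Section \ref{sec:relation} shows how nested lattices produce BA $M$-tuples, and Section \ref{sec:chain} constructs the lattices. Section \ref{sec:main} gives the resulting bound for $C_M$. Section \ref{sec:discussion} is a short discussion, and all proofs are collected in Section \ref{sec:proofs}.

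\section{Background Results in Number Theory}\label{sec:background}

Minkowski proved that $C_M\le(M/(M+1))^M$ (see Schmidt (1980), Chapter II), and Spohn (1968) obtained an upper bound which tends to $1/\pi$. Davenport (1955) showed that $1/C_M$ is the critical determinant of the star body
\begin{equation}\label{star}
|x_0|\ \max_{1\le i\le M}|x_i|^M<1 .
\end{equation}
Lower bounds have come from number fields. Furtw\"angler (1927) proved that $C_M\ge|d|^{-1/2}$, where $d$ is the discriminant of any real field of degree $M+1$. This was refined by Cassels (1955), Cusick (1980), Krass (1985) and Basalov (2018), and the last paper surveys the subject. For example, Krass gained a factor $(16/9)^{\lfloor M/4\rfloor}$. Since $|d|^{1/M}\ge\pi e^2/4-o(1)$ by Minkowski's discriminant bound, the resulting estimate is exponentially small for every choice of the field.

The problem with a single bound $Q$ on the denominators is better understood. Aliev \& Gruber (2006) showed that the multiples of a rational point can imitate any prescribed lattice. Buys, Polak \& Zuiddam (2025) constructed dense lattice packings of cubes in tori in connection with Shannon capacity. These results concern one scale, whereas \eqref{defs} involves infinitely many.

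We use the following notation. For a matrix $A$, let $|A|$ be its largest absolute row sum. Thus $|x|$ is the maximum norm of a column $x$, $|\xi|$ is the $\ell^1$-norm of a row $\xi$, and $|AA'|\le|A|\,|A'|$. The standard basis columns are $e_1,e_2,\ldots$. All lattices have full rank. For a lattice $X$ of columns, $\lambda(X)$ is the least norm of a nonzero element, and $X^*$ is the lattice of rows $\xi$ with $\xi X\subset\ZZ$. The covering radii of $X$ and $X^*$ in the norm $|\cdot|$ are denoted by $\mu(X)$ and $\mu(X^*)$.

The proofs of our lower bounds quote three results.
\begin{itemize}
\item[(M)] {\em Minkowski's second theorem} (Cassels (1959), Chapter VIII). If the unit ball of a norm on $\RR^d$ has volume $2^d$, then the product of the successive minima of $\ZZ^d$ is at most $1$.
\item[(D)] {\em Davenport's lemma} (Davenport (1955); see also Cassels (1959), Chapter I, and Lekkerkerker (1961), Theorem 1a). If $Z$ is a real $M\times(M+1)$ matrix of rank $M$, then, as $\sigma\to\infty$, there are matrices in $GL_{M+1}(\ZZ)$ whose first $M$ rows are $\sigma Z+o(\sigma)$.
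\item[(I)] {\em Primes in short intervals} (Ingham (1937)). For all large $y$, the interval $(y,y+y^{2/3}]$ contains a prime.
\end{itemize}

\section{Construction of a BA $M$-tuple on a specified interval}\label{sec:interval}

Let $U=[a,b]$, $\delta=b-a>0$ and
$$
\kappa=\kappa(U)=\min_{q\ge1}\ \max_{x\in U}\|qx\| .
$$
The maximum equals $1/2$ whenever $q\delta\ge1$. Hence the minimum is attained at some $q\le\lceil1/\delta\rceil$, and $0<\kappa\le1/2$. Put
\begin{equation}\label{BR}
B=\kappa-\frac{3\ln M}{M},\qquad R=2^{M^2}.
\end{equation}

We subdivide $U^M$ repeatedly and discard the cubes which come too close to a rational point. The losses are controlled by an induction over two consecutive levels, as in Peres \& Schlag (2010). Using the geometry of a lattice at one time to control later losses is a familiar idea from the study of bounded orbits; see Kleinbock \& Margulis (1996). Here we need an estimate with explicit dependence on $M$.

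\begin{lemma}\label{lem:count}
Let $M$ be large enough in terms of $U$. Let $Q\ge1$ and $\ell=\delta2^{-M}Q^{-1-1/M}$. Suppose that $c\in\RR^M$ satisfies $\|qc\|\ge Bq^{-1/M}$ for $1\le q\le Q$. Then
$$
\sum q^{-M-1}\le12e^4M^3\ell^M,
$$
where the sum is over $(p,q)\in\ZZ^M\times\ZZ$ with $RQ<q\le R^2Q$ and $|p/q-c|\le(1/2+1/M)\ell$.
\end{lemma}

\begin{theorem}\label{th:interval}
If $M$ is large enough in terms of $U$, there is $\beta\in U^M$ such that
$$
\|q\beta\|\ge\Big(\kappa(U)-\frac{3\ln M}{M}\Big)\,q^{-1/M}\qquad\text{for all }q\ge1 .
$$
On the other hand, $B^*(M,U)\le\kappa(U)\lceil1/\delta\rceil^{1/M}$ for every $M$. In particular, $B^*(M,U)\to\kappa(U)$ as $M\to\infty$.
\end{theorem}

\section{Relation to nested lattice packings}\label{sec:relation}

Let $m$ and $n$ be positive integers, let $\Theta,K\ge1$, and put $\rho_j=2^{-j/m}$. We call a sequence of lattices $X_0\subset X_1\subset\cdots$ in $\RR^n$ an {\em $(m,\Theta,K)$-chain} if, for all $j\ge0$,
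\begin{itemize}
\item[(C1)] the group $X_{j+1}/X_j$ is cyclic;
\item[(C2)] $\lambda(X_j)\ge\rho_j$;
\item[(C3)] $\det X_j\le\Theta\rho_j^{\,n}$;
\item[(C4)] $\mu(X_j)\le K\rho_j$ and $\mu(X_j^*)\le K/\rho_j$.
\end{itemize}
Conditions (C2) and (C3) say that $X_j$ packs cubes of side $\rho_j$ with density at least $1/\Theta$. We shall construct rational points $r_j\in\QQ^M$, with $M$ slightly larger than $n$, whose multiples imitate $X_j$. The required tuple will be their limit.

Fix an invertible $M\times M$ matrix $\Delta$. A {\em frame} for $r\in\QQ^M$ is a triple $(L,H,s)$, consisting of a lattice $L=G^{-1}\ZZ^M$, an invertible $M\times M$ matrix $H$ and a row $s$, such that
\begin{equation}\label{frame}
\Gamma=\begin{pmatrix}GH\Delta&-GH\Delta r\\ s\Delta&a_0\end{pmatrix}\in GL_{M+1}(\ZZ)
\end{equation}
for some integer $a_0$. This condition does not depend on the choice of $G$. Here $L$ is the lattice to be imitated, and $H$ records the distortion. Part (iii) of the next lemma is a multidimensional form of the recurrence for the convergents of a continued fraction.

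\begin{lemma}\label{lem:frame}
Let $(L,H,s)$ be a frame for $r$, and let $D=|\det(H\Delta)|/\det L$.
\begin{itemize}
\item[(i)] The number $D$ is the least common denominator of $r$. For $p\in\ZZ^M$ and integers $0<q<D$, the vector $H\Delta(p-qr)$ is a nonzero element of $L$.
\item[(ii)] If $T$ is invertible and $\xi\in L^*$, then $(TL,TH,s)$ and $(L,H,s+\xi H)$ are frames for $r$.
\item[(iii)] Let $L'\supset L$ be a lattice with $[L':L]=N$. Let $v\in L'$ and $\xi\in L^*$ satisfy $\xi v-1/N\in\ZZ$, and put
\begin{equation}\label{exchange}
H'=H+vs,\qquad s'=\xi H+(\xi v-1/N)s .
\end{equation}
If $H'$ is invertible, then $(L',H',s')$ is a frame for a point $r'$ with $r'-r=\pm D^{-1}(H'\Delta)^{-1}v$.
\end{itemize}
\end{lemma}

There are two obstacles to iterating \eqref{exchange} along a chain. First, $v$ has size about $\rho_j$ and $s$ has size about $1/\rho_j$, so the distortion $vs$ need not be small. We therefore add $g$ auxiliary coordinates, which are refined in turn, each by a large factor. Such a refinement makes $s$ very short for the next step. Second, even small distortions accumulate over infinitely many steps. We cancel them by automorphisms of $L$ which approximate elementary matrices $E_{il}(\tau)=I+\tau e_ie_l^{T}$, $i\ne l$. With $M=n+g$, this is possible when exactly one of $i,l$ exceeds $n$. We then call $E_{il}(\tau)$ {\em mixed}.

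\begin{lemma}\label{lem:factor}
Let $M=n+g$ with $n,g\ge1$. If an $M\times M$ matrix $A$ satisfies $\det A=1$ and $|A-I|\le\theta\le1/(100M)$, then $A^{-1}$ is a product of at most $20M^2$ mixed matrices $E_{il}(\tau)$ with $0<|\tau|\le2(M\theta)^{1/4}$.
\end{lemma}

\begin{theorem}\label{th:transfer}
There is an absolute constant $K_0$ with the following property. Suppose that an $(m,\Theta,K)$-chain exists in $\RR^n$. Let $S=K^{30}$, let $g$ be an integer with $S^3\le2^{g/m}\le S^4$, and let $M=n+g$. If $K\ge\max(M,K_0)$, then the tuples $\beta$ satisfying
$$
\liminf_{q\to\infty}\ q\,\|q\beta\|^M\ \ge\ \Theta^{-1}\,2^{-M/m}\,S^{-11g}
$$
are dense in $\RR^M$.
\end{theorem}

\section{Construction of nested lattice packings of cubes}\label{sec:chain}

It is classical that a lattice with a triangular basis matrix tiles space by boxes whose sides are the diagonal entries. Passing to a larger lattice can only divide these entries by integers, whereas we need to divide all of them by a number close to $1$.

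The way around this is to change the order of the coordinates. We index the coordinates by a planar grid and impose congruences along $k$ directions. If the grid is ordered by a linear functional, the first nonzero coordinate of a lattice vector is divisible by $k$ of the moduli. Which moduli these are depends on the functional. At each stage we halve a fraction $1/k$ of the diagonal entries and rotate the functional past one of the directions. The moduli are chosen so that the combined effect on every coordinate is a factor close to $2^{-1/k}$. The only losses come from this step size and from the boundary of the grid.

\begin{lemma}\label{lem:chain}
Let $k$ be a sufficiently large integer, let $m$ be a positive multiple of $k$, and let $n=mh$ with $h$ a positive integer. For every $K\ge nk^{23k}$, there is an $(m,\Theta,K)$-chain in $\RR^n$ with
$$
\Theta=4^{n/k}\,k^{11k(h+km)} .
$$
\end{lemma}

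\section{Asymptotical lower bound for the simultaneous approximation constant}\label{sec:main}

Theorem \ref{th:transfer} and Lemma \ref{lem:chain} yield the main result.

\begin{theorem}\label{th:main}
There is an absolute constant $c>0$ such that, for all sufficiently large $M$, the BA $M$-tuples $\beta$ with
$$
\liminf_{q\to\infty}\ q\,\|q\beta\|^M\ \ge\ \exp\big(-cM^{4/5}\ln M\big)
$$
are dense in $\RR^M$. Consequently,
$$
1-\frac{c\ln M}{M^{1/5}}\ \le\ C_M^{1/M}\ \le\ 1,\qquad\text{and}\qquad\lim_{M\to\infty}C_M^{1/M}=1 .
$$
\end{theorem}

By density, these tuples can be placed on any specified interval. By Davenport's theorem, the critical determinant of \eqref{star} is $e^{o(M)}$. On the exponential scale it is thus no larger than that of the cube $\max_{0\le i\le M}|x_i|<1$, although the body \eqref{star} has infinite volume.

\section{Discussion}\label{sec:discussion}

We determined the limit, as $M\to\infty$, of the best constant for BA $M$-tuples in two senses. It is $\kappa(U)\le1/2$ if all denominators are counted, and it is $1$ if finitely many are ignored. In each case the elementary obstruction is the only one that survives in the limit. In the first case this is a single small denominator, and in the second it is the pigeonhole principle.

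For boxcar deconvolution with half-widths in $U$, Theorem \ref{th:interval} applied to $2U$ gives a design with
$$
\max_{1\le l\le M}|\sin(2\pi qu_l)|\ge\big(2\kappa(2U)-o(1)\big)\,q^{-1/M},\qquad q\ge1,
$$
where $o(1)$ does not depend on $q$. Hence the factor $\exp(-6M\ln M)$ in the bound of Pensky \& Sapatinas (2011) is not inherent in the design problem. We do not derive risk bounds here.

Several questions remain. We do not claim that the exponent $4/5$ is optimal, and we do not determine the order of $\ln C_M$. The tuples in Theorems \ref{th:interval} and \ref{th:main} are different, and we have not shown that one sequence of tuples can attain both limits in \eqref{limits}. It would also be interesting to know whether Theorem \ref{th:main} has an analogue for $M$ linear forms in $M$ variables.

\section{Proofs}\label{sec:proofs}

\noindent{\bf Proof of Lemma \ref{lem:count}.}
Consider the norm $\Phi(p,q)=\max(|q|/Q,\ Q^{1/M}|p-qc|)$ on $\RR^{M+1}$. Its unit ball has volume $2^{M+1}$. Every nonzero integer point has $\Phi\ge B$. This is clear if $q=0$ or $|q|>Q$, and otherwise it follows from the hypothesis. By (M), all successive minima are at most $B^{-M}$. Hence $\ZZ^{M+1}$ has a measurable fundamental domain $\mathcal F$ on which $\Phi\le\phi:=(M+1)B^{-M}$.

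Let $Y\ge RQ$. Since $B\ge\kappa/2$ and $R=2^{M^2}$, for large $M$ we have $\phi Q\le Y$ and $\phi Q^{-1/M}\le Y\ell/M$. Consider the integer points with $0<q\le Y$ and $|p-qc|\le(1/2+1/M)Y\ell$. The translates of $\mathcal F$ by these points are disjoint and lie in the set
$$
-Y\le q\le2Y,\qquad|p-qc|\le(1/2+2/M)Y\ell .
$$
So there are at most $3e^4Y^{M+1}\ell^M$ such points. The terms with $2^{-1/M}Y<q\le Y$ therefore contribute at most $12e^4\ell^M$ to the sum. The range $(RQ,R^2Q]$ is a union of $M^3$ ranges of this form. \hfill$\Box$

\bigskip
\noindent{\bf Proof of Theorem \ref{th:interval}.}
For the upper bound, take in \eqref{defs} a denominator $q\le\lceil1/\delta\rceil$ at which the minimum defining $\kappa$ is attained.

For the lower bound, let $M$ be large, let $B$ and $R$ be as in \eqref{BR}, and put $B'=(1+1/M)B$. Then
\begin{equation}\label{Bprime}
B'\le\kappa-2M^{-1}\ln M,\qquad(2B')^M\le M^{-4}.
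\end{equation}
For $i\ge0$, let $Q_i=R^i$ and divide $U^M$ into closed cubes of side $\ell_i=\delta2^{-M}Q_i^{-1-1/M}$, called cubes of level $i$. These subdivisions are dyadic, hence nested. Call a cube of level $i$ {\em good} if its ancestors are good and all its points satisfy $\|q\beta\|\ge Bq^{-1/M}$ for $1\le q\le Q_i$. Let $V_i$ be the proportion of good cubes at level $i$. By compactness, it suffices to show that $V_i>0$ for all $i$.

Suppose that a cube of level $i$ contains a point with $|q\beta-p|<Bq^{-1/M}$, where $1\le q\le Q_i$. Since $\ell_i\le M^{-1}Bq^{-1-1/M}$, the whole cube lies in
$$
\mathcal D(p,q)=\{\beta:\ |\beta-p/q|<B'q^{-1-1/M}\}.
$$
By \eqref{Bprime}, this set has volume at most $M^{-4}q^{-M-1}$.

We first estimate $V_1$. Let $\pi_q(t)$ be the proportion of $x\in U$ with $\|qx\|<t$. For $0<t\le\kappa$,
\begin{equation}\label{piq}
\pi_q(t)\le1-(\kappa-t),\qquad\pi_q(t)\le2t\big(1+(q\delta)^{-1}\big).
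\end{equation}
The second bound holds because $qU$ is covered by $\lceil q\delta\rceil$ unit intervals. If $q\delta\ge1$, then $qU$ contains $\lfloor q\delta\rfloor\ge q\delta/2$ nonoverlapping unit intervals, so $1-\pi_q(t)\ge1/2-t\ge\kappa-t$. If $q\delta<1$, take $y\in qU$ with $\|y\|\ge\kappa$. The points of $qU$ within $\kappa-t$ of $y$ have measure at least $\min(q\delta,\kappa-t)\ge q\delta(\kappa-t)$. This proves the first bound. Using the first bound for $q\le M$ and the second for $q>M$, we obtain
$$
1-V_1\le\sum_{q\le R}\pi_q(B'q^{-1/M})^M\le M\cdot M^{-2}+e^{1/\delta}M^{-4}(1+\ln R)\le\tfrac12 .
$$
In particular, $V_1>0$ and $V_1\ge V_0/2$.

Now consider a cube of level $i+2$ which is not good but whose parent is good. It lies in some $\mathcal D(p,q)$ with $Q_{i+1}<q\le Q_{i+2}$. The point $p/q$ is within $q^{-1-1/M}\le\ell_i/M$ of its ancestor of level $i$. Applying Lemma \ref{lem:count} to the center of each good cube of level $i$ gives
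$$
V_{i+2}\ge V_{i+1}-12e^4M^{-1}V_i\ge V_{i+1}-V_i/4 .
$$
Thus $V_{i+1}\ge V_i/2$ implies $V_{i+2}\ge V_{i+1}/2$, and all $V_i$ are positive. \hfill$\Box$

\bigskip
\noindent{\bf Proof of Lemma \ref{lem:frame}.}
(i) We have $D=|\det(GH\Delta)|$, which is an integer, and $\det\Gamma=\det(GH\Delta)\,(s\Delta r+a_0)$. Hence
\begin{equation}\label{kernel}
\Gamma\begin{pmatrix}r\\1\end{pmatrix}=\begin{pmatrix}0\\ \pm1/D\end{pmatrix}.
\end{equation}
Since $\Gamma$ is unimodular, an integer $q$ satisfies $qr\in\ZZ^M$ exactly when $D$ divides $q$. The first $M$ entries of $\Gamma\binom pq$ form the integer vector $GH\Delta(p-qr)$, which gives the second claim.

(ii) For the first triple, replace $G$ by $GT^{-1}$ and keep $\Gamma$. For the second, add to the last row of $\Gamma$ the combination of the first $M$ rows with the integer coefficients $\xi G^{-1}$.

(iii) Write $L'=G'^{-1}\ZZ^M$. The matrix
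$$
\gamma=\begin{pmatrix}G'G^{-1}&G'v\\ \xi G^{-1}&\xi v-1/N\end{pmatrix}
$$
has integer entries. Its upper left block has determinant $\pm N$, and the Schur complement of this block is $(\xi v-1/N)-\xi v=-1/N$. So $\gamma\in GL_{M+1}(\ZZ)$. The two left blocks of $\gamma\Gamma$ are $G'H'\Delta$ and $s'\Delta$. Define $r'$ by writing the upper right block as $-G'H'\Delta r'$. Multiplying \eqref{kernel} by $\gamma$ gives $G'H'\Delta(r-r')=\pm G'v/D$, as required. \hfill$\Box$

\bigskip
\noindent{\bf Proof of Lemma \ref{lem:factor}.}
Since $E_{il}(\tau)^{-1}=E_{il}(-\tau)$, it suffices to factor $A$. Write $A=I+(\varepsilon_{il})$ and perform one step of Gaussian elimination. The $i$-th absolute row sum of the Schur complement minus the identity is at most
$$
\theta-|\varepsilon_{i1}|+|\varepsilon_{i1}|\,\frac{\theta-|\varepsilon_{11}|}{1-|\varepsilon_{11}|}\le\theta .
$$
By induction, $A=A_-\diag(d_1,\ldots,d_M)A_+$, where $|d_i-1|\le\theta$, and $A_-$ and $A_+$ are unit triangular with off-diagonal entries at most $2\theta$ in modulus. A unit triangular matrix is the product, in a suitable order, of the elementary matrices given by its off-diagonal entries.

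Since $d_1\cdots d_M=1$, the diagonal factor is the product over $i<M$ of the matrices $\diag(u,u^{-1})$ acting on the coordinates $i,i+1$, where $u=d_1\cdots d_i$ and $|u-1|\le2M\theta$. Choose $x,y$ with $xy=u-1$ and $|x|=|y|$. Then
$$
\diag(u,u^{-1})=E_{21}(-y/u)\,E_{12}(x)\,E_{21}(y)\,E_{12}(-x/u).
$$
So $A$ is a product of at most $5M^2$ elementary matrices with parameters at most $3(M\theta)^{1/2}$ in modulus. If a factor $E_{ij}(\tau)$ is not mixed, choose $l>n$ when $i,j\le n$, and $l\le n$ when $i,j>n$. Write $\tau=xy$ with $|x|=|y|$ and use
$$
E_{ij}(xy)=E_{il}(x)\,E_{lj}(y)\,E_{il}(-x)\,E_{lj}(-y).
$$
Finally, omit the factors with parameter zero. \hfill$\Box$

\bigskip
\noindent{\bf Proof of Theorem \ref{th:transfer}.}
Throughout, $K_0$ is taken large enough for the numerical inequalities below. Columns and rows of length $n$ are extended by zeros to length $M$. We take $\Delta=\sigma\Delta_1$, where $\Delta_1=\diag(I_n,S^{-2}I_g)$ and $\sigma$ is large.

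The construction proceeds in {\em steps} $j=0,1,2,\ldots$. The steps are grouped into {\em cycles} of $g$ steps, and the cycles into {\em rounds} of $20M^2$ cycles. At the beginning of step $j$ we shall have a point $r_j$ with a frame $(L,H,s)=(L_j,H_j,s_j)$ such that
\begin{gather}
L=X_j\times t_1\ZZ\times\cdots\times t_g\ZZ,\qquad\frac{\rho_j}{4S}\le t_l\le S^5\rho_j\quad(1\le l\le g),\label{inv1}\\
|H-I|\le1/K,\qquad|s|\le4K/\rho_j .\label{inv2}
\end{gather}
The spacings $t_l$ vary with $j$. At the beginning of each round we shall have, in addition,
\begin{equation}\label{inv3}
\det H=1,\qquad|H-I|\le K^{-23}.
\end{equation}

\medskip
{\em The initial frame.} Let $\alpha\in\RR^M$ be arbitrary. Put $t_1=\cdots=t_g=S$, write $L_0=G^{-1}\ZZ^M$, and apply (D) to $Z=(G\Delta_1,\,-G\Delta_1\alpha)$. For large $\sigma$, the resulting matrix has the form \eqref{frame} with $r=r_0$, where $H\to I$ and $r_0\to\alpha$ as $\sigma\to\infty$. Moving the scalar $(\det H)^{1/M}$ from $H$ to $\sigma$, we obtain \eqref{inv3}. Since $\mu(L_0^*)\le K+g/S\le2K$, there is $\xi\in L_0^*$ with $|sH^{-1}+\xi|\le2K$. We replace $s$ by $s+\xi H$, using Lemma \ref{lem:frame}(ii). Then \eqref{inv1} and \eqref{inv2} hold for $j=0$. From now on $\sigma$ is fixed.

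\medskip
{\em Description of a round.} Let $H_*$ be the value of $H$ at the beginning of the round. By \eqref{inv3}, Lemma \ref{lem:factor} and $M\le K$,
$$
H_*^{-1}=E_\nu\cdots E_1,\qquad\nu\le20M^2\le K^3,\qquad0<|E_c-I|\le K^{-5},
$$
where each $E_c$ is mixed. Let step $j$ be the $l$-th step of the $c$-th cycle of the round, and put $f=e_{n+l}$. We check below that, at the beginning of this step,
\begin{equation}\label{active}
t_l\ge S\rho_j .
\end{equation}
The step consists of the following operations, each applied to the current frame. In the estimates we assume that $|H|\le2$.

\begin{itemize}
\item[(a)] This is performed only if $c\le\nu$ and $E_c=I+\tau e_if^{T}$ with $i\le n$. By (C4), choose $v\in X_j$ with $|v-\tau t_le_i|\le K\rho_j$, and put $T=I+vf^{T}/t_l$. Both $T$ and $T^{-1}=I-vf^T/t_l$ map $L$ into $L$, so $TL=L$. By \eqref{active}, $|T-E_c|\le K/S$. Replace $H$ by $TH$, using Lemma \ref{lem:frame}(ii).

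\item[(b)] Put $N=\lceil St_l/\rho_j\rceil\ge S^2$. Apply Lemma \ref{lem:frame}(iii) with $v=(t_l/N)f$ and $\xi=f^{T}/t_l$, where $L'$ is obtained by replacing $t_l$ with $t_l/N$. Here $\xi v=1/N$ and $|v|\le\rho_j/S$. So $H$ changes by $vs$, with $|vs|\le4K/S$, and the new row is $\xi H$. After this operation,
\begin{equation}\label{afterb}
\frac{\rho_j}{2S}\le t_l\le\frac{\rho_j}{S},\qquad|s|\le\frac{2}{S\rho_j}.
\end{equation}

\item[(c)] This is performed only if $c\le\nu$ and $E_c=I+\tau fe_i^{T}$ with $i\le n$. By (C4), choose $\xi\in X_j^*$ with $|\xi-\tau e_i^{T}/t_l|\le K/\rho_j$, and put $T=I+t_lf\xi$. As in (a), $TL=L$. By \eqref{afterb}, $|T-E_c|\le K/S$. Replace $H$ by $TH$.

\item[(d)] Put $N=[X_{j+1}:X_j]$. By (C1) and (C4), there is $v\in X_{j+1}$ which generates $X_{j+1}/X_j$ and satisfies $|v|\le K\rho_j$. The homomorphism $X_{j+1}\to\RR/\ZZ$ which vanishes on $X_j$ and sends $v$ to $1/N$ is given by a row $\xi\in X_j^*$. This row is determined modulo $X_{j+1}^*$, so we may take $|\xi|\le K/\rho_{j+1}$. Apply Lemma \ref{lem:frame}(iii), where $L'$ is obtained by replacing $X_j$ with $X_{j+1}$. By \eqref{afterb}, $|vs|\le2K/S$, and the new row has norm at most
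$$
\frac{2K}{\rho_{j+1}}+(2K^2+1)\frac{2}{S\rho_j}\le\frac{4K}{\rho_{j+1}} .
$$
\end{itemize}
After the last step of the round, replace $(L,H)$ by $(TL,TH)$, where $T=\diag(1,\ldots,1,1/\det H)$. We call this the {\em normalization}. Its only effect on $L$ is to rescale $t_g$.

\medskip
{\em Verification of \eqref{inv1}--\eqref{active}.} We argue by induction over the operations. A round contains at most $4gK^3\le4K^4$ operations. Each replaces $H$ by $EH+\mathcal E$ with $|\mathcal E|\le4K/S$, where $E=E_c$ in (a) and (c), and $E=I$ in (b) and (d). Each $E_c$ is used exactly once, in the $c$-th cycle. Any product of consecutive matrices $E_c$ is within $(1+K^{-5})^{K^3}-1\le2K^{-2}$ of $I$. Hence, at any moment when exactly $E_1,\ldots,E_c$ have been used,
$$
|H-E_c\cdots E_1H_*|\le2\cdot4K^4\cdot4K/S=32K^{-25}.
$$
It follows that $|H-I|\le1/K$ after every operation. This justifies the assumption $|H|\le2$ and the invertibility required in Lemma \ref{lem:frame}(iii). Together with the estimate in (d), it gives \eqref{inv2}.

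Just before the normalization, $|H-I|\le32K^{-25}$. The eigenvalues of $H$ are then within $32K^{-25}$ of $1$, so $|\det H-1|\le64K^{-24}$. The normalization therefore restores \eqref{inv3} and multiplies $t_g$ by a factor in $[1/2,2]$.

It remains to check the spacings. Until its first refinement, $t_l=S$ and $1\le1/\rho_j\le2^{g/m}\le S^4$, so \eqref{inv1} and \eqref{active} hold for it. After a refinement at step $j$, it satisfies \eqref{afterb}. Before its next refinement, at step $j+g$, it undergoes at most one normalization. At the beginning of each step $j'$ with $j<j'\le j+g$, we therefore have $1/(4S)\le t_l/\rho_{j'}\le2S^3$. For $j'=j+g$ we also have $t_l/\rho_{j'}\ge2^{g/m}/(4S)\ge S^2/4\ge S$. This completes the induction.

\medskip
{\em Convergence.} Let $D_j$ be the least common denominator of $r_j$. Since $|H-I|\le1/K$ and $M\le K$, at all times $1/4\le|\det H|\le3$ and $|H^{-1}-I|\le1/2$. Only operations (b) and (d) change the rational point. By Lemma \ref{lem:frame}(i), each multiplies its denominator by at least $N/12$. So the denominator after (b) is at least $D_j$, and $D_{j+1}\ge S^2D_j/144\ge2D_j$. In both operations $|v|\le K\rho_j$. Since $|\Delta^{-1}|=S^2/\sigma$, Lemma \ref{lem:frame}(iii) gives $|r_{j+1}-r_j|\le4KS^2\rho_j/(\sigma D_j)$. Thus $r_j$ converges to a point $\beta$, and
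\begin{equation}\label{tail}
|\beta-r_j|\le\frac{8KS^2\rho_j}{\sigma D_j}.
\end{equation}
Taking $j=0$ shows that $\beta$ is as close to $\alpha$ as we wish if $\sigma$ was chosen large enough.

\medskip
{\em The lower bound.} Let $1\le q\le D_j/S^3$ and $p\in\ZZ^M$. Put $x=p-qr_j$, $y=\Delta x$ and $z=H_jy$. By Lemma \ref{lem:frame}(i), $z$ is a nonzero element of $L_j$. If its first $n$ coordinates are not all zero, then (C2) gives
$$
\rho_j\le|z|\le(1+1/K)\,\sigma|x| .
$$
Otherwise, by \eqref{inv1}, $|z|=|z_i|\ge\rho_j/(4S)$ for some $i>n$. Since $|y-z|\le|z|/2$, we get $\sigma S^{-2}|x_i|=|y_i|\ge\rho_j/(8S)$, and so $\sigma|x|\ge\rho_j$. In both cases $\sigma|x|\ge(1-1/K)\rho_j$. By \eqref{tail},
\begin{equation}\label{scale}
\sigma\|q\beta\|\ge\Big(1-\frac1K-\frac{8K}{S}\Big)\rho_j\ge\Big(1-\frac2K\Big)\rho_j,\qquad1\le q\le D_j/S^3 .
\end{equation}
On the other hand, (C3) and \eqref{inv1} give
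$$
D_j=\frac{|\det H_j|\,\sigma^MS^{-2g}}{\det L_j}\ge\frac{\sigma^M}{4\,\Theta\,S^{7g}\rho_j^M}.
$$
Given $q>D_0/S^3$, choose $j$ with $D_j/S^3<q\le D_{j+1}/S^3$, and use \eqref{scale} at the index $j+1$. Since $(1-2/K)^M\ge1/16$,
$$
q\|q\beta\|^M\ge\frac{D_j}{S^3}\cdot\frac{\rho_{j+1}^M}{16\,\sigma^M}\ge\frac{2^{-M/m}}{64\,\Theta\,S^{7g+3}}\ge\Theta^{-1}2^{-M/m}S^{-11g}.
$$
This completes the proof. \hfill$\Box$

\bigskip
\noindent{\bf Proof of Lemma \ref{lem:chain}.}
{\em The moduli.} Let $P=k^{10}$. For $0\le r<k$, consider the interval
$$
J_r=\big[\,2^{-r/k}P,\ 2^{-r/k+1/k^2}P\,\big].
$$
These intervals are disjoint, lie in $[P/2,2P]$ and have length at least $k^8/3$. Since $(2P)^{2/3}\le2k^{20/3}$, it follows from (I) that each contains at least $k$ primes when $k$ is large. We can therefore choose $k^2$ distinct odd primes
$$
p_{i,u}\in J_{(u-i)\bmod k},\qquad0\le i<k,\quad u\in\ZZ/k\ZZ .
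$$
We regard $p_{i,u}$ as a periodic function of $u\in\ZZ$. These primes satisfy $p_{i,u}\le k^{11}$ and
\begin{equation}\label{ratio}
\frac{p_{i,u}}{p_{i,u-1}}\ \ge\ 2^{\,\II(u\bmod k\,=\,i)-1/k-1/k^2}.
\end{equation}
Put $W_u=\prod_{i=0}^{k-1}p_{i,u-1}$, so that $1\le W_u\le k^{11k}$.

\medskip
{\em The columns.} Define the $h\times h$ matrix $A$ by $Ae_w=2e_w-e_{w+1}$ for $w<h$ and $Ae_h=2e_h$. For $\nu\ge0$, put $Y_\nu=A^{-\nu}\ZZ^h\subset\ZZ[1/2]^h$. Then $Y_\nu\subset Y_{\nu+1}$. The quotient is isomorphic to $\ZZ^h/A\ZZ^h$, which is generated by $e_1$. The matrix $A^{-\nu}$ is lower triangular with diagonal entries $2^{-\nu}$. Hence $\det Y_\nu=2^{-\nu h}$, and the first nonzero coordinate of a nonzero element of $Y_\nu$ belongs to $2^{-\nu}\ZZ$. Rounding one coordinate at a time gives
\begin{equation}\label{covY}
\mu(Y_\nu)\le2^{-\nu-1},\qquad\mu(Y_\nu^*)\le h\,2^{\nu-1}.
\end{equation}

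\medskip
{\em The lattices.} Index the coordinates of $\RR^n$ by the grid $\Omega=\{1,\ldots,m\}\times\{1,\ldots,h\}$, and set $x(u,w)=0$ for $(u,w)\in\ZZ^2\setminus\Omega$. List the numbers $1,\ldots,m$ in nondecreasing order of $u\bmod k\in\{0,\ldots,k-1\}$, and repeat this list periodically. Let $\nu_j(u)$ be the number of occurrences of $u$ among the first $j$ terms. Then
\begin{equation}\label{nu}
\sum_{u=1}^m\nu_j(u)=j,\qquad\rho_j/2\le2^{-\nu_j(u)}\le2\rho_j .
\end{equation}
Let $Z_j$ consist of all $x\in\RR^n$ such that $x(u,\cdot)\in Y_{\nu_j(u)}$ for $1\le u\le m$ and
\begin{equation}\label{cong}
x(u,w)-x(u+1,w+i)\in p_{i,u}\,\ZZ[1/2],\qquad(u,w)\in\ZZ^2,\quad0\le i<k .
\end{equation}
We view \eqref{cong} as a condition on an edge with left end $(u,w)$, right end $(u+1,w+i)$ and label $p_{i,u}$. Only the finitely many edges which meet $\Omega$ impose a restriction. Each defines a subgroup of $\prod_uY_{\nu_j(u)}$ of index at most its label. So $Z_j$ is a lattice. Let $X_j$ be the image of $Z_j$ under the diagonal map
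$$
x(u,w)\ \longmapsto\ 4^{1/k}\,x(u,w)/W_u ,
$$
which does not depend on $j$.

\medskip
{\em Condition (C1).} From $j$ to $j+1$, exactly one of the numbers $\nu_j(u)$ increases, and it increases by $1$. The conditions \eqref{cong} do not change. Hence $Z_j\subset Z_{j+1}$, and $Z_{j+1}/Z_j$ embeds in a cyclic group $Y_{\nu+1}/Y_\nu$.

\medskip
{\em Condition (C2).} First let $j=dm+cm/k$ with integers $d\ge0$ and $0\le c<k$. Then
$$
\nu_j(u)=d+\II(u\bmod k<c).
$$
Given a nonzero $x\in Z_j$, choose a point $(u,w)$ of its support which minimizes $w-(c-\frac12)u$. Then $x$ vanishes at the points
$$
(u,w')\ \text{ for }w'<w,\qquad(u-1,w-i)\ \text{ for }c\le i<k,\qquad(u+1,w+i)\ \text{ for }0\le i<c .
$$
By the first family, $2^{\nu_j(u)}x(u,w)$ is a nonzero integer. By the other two families and \eqref{cong}, this integer is divisible by the distinct odd primes $p_{i,u-1}$, $i\ge c$, and $p_{i,u}$, $i<c$. Using \eqref{ratio}, we obtain
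$$
\frac{|x(u,w)|}{W_u}\ \ge\ 2^{-\nu_j(u)}\prod_{i<c}\frac{p_{i,u}}{p_{i,u-1}}\ \ge\ 2^{-d-c/k-c/k^2}\ \ge\ 2^{-1/k}\rho_j .
$$
Thus $\lambda(X_j)\ge2^{1/k}\rho_j$ whenever $m/k$ divides $j$. For general $j$, let $j'\ge j$ be the next multiple of $m/k$. Then $\lambda(X_j)\ge\lambda(X_{j'})\ge2^{1/k}\rho_{j'}\ge\rho_j$.

\medskip
{\em Condition (C3).} By \eqref{nu}, the lattice $\prod_uY_{\nu_j(u)}$ has determinant $2^{-hj}=\rho_j^{\,n}$. The index of $Z_j$ in it is at most the product of the labels of the edges which meet $\Omega$. The edges with right end in $\Omega$ contribute exactly $\prod_{(u,w)\in\Omega}W_u$, and this factor is cancelled by the diagonal map. For each $i$, at most $h+km$ further edges meet $\Omega$. Hence
$$
\det X_j\le4^{n/k}\,k^{11k(h+km)}\rho_j^{\,n}.
$$

\medskip
{\em Condition (C4).} Every edge at $(u,w)$ has a label dividing $W_uW_{u+1}$. Therefore
$$
\prod_uW_uW_{u+1}Y_{\nu_j(u)}\subset Z_j,\qquad\prod_uY_{\nu_j(u)}^*\subset Z_j^* .
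$$
By \eqref{covY} and \eqref{nu}, $\mu(Z_j)\le k^{22k}\rho_j$ and $\mu(Z_j^*)\le n/\rho_j$. It follows that $\mu(X_j)\le2k^{22k}\rho_j\le K\rho_j$ and $\mu(X_j^*)\le nk^{11k}/\rho_j\le K/\rho_j$. \hfill$\Box$

\bigskip
\noindent{\bf Proof of Theorem \ref{th:main}.}
For large $M$, put
$$
k=\lfloor M^{1/5}/\ln M\rfloor,\qquad m=k\lfloor M^{2/5}/k\rfloor,\qquad K=Mk^{23k},\qquad S=K^{30}.
$$
Then $m\sim M^{2/5}$ and $\ln S=O(M^{1/5})$. The interval $[3m\log_2S,\ 4m\log_2S]$ has length at least $m$, so it contains an integer $g\equiv M\pmod m$. Since $g=O(M^{3/5})$, the number $n=M-g$ is positive, and $n=mh$ with an integer $h=O(M^{3/5})$.

Lemma \ref{lem:chain} provides an $(m,\Theta,K)$-chain in $\RR^n$ with
$$
\ln\Theta=O\big(M/k+k(h+km)\ln k\big)=O(M^{4/5}\ln M).
$$
All hypotheses of Theorem \ref{th:transfer} hold. Moreover, $M/m=O(M^{3/5})$ and $g\ln S=O(M^{4/5})$. This gives the stated lower bound on a dense set of $\beta$. Each such $\beta$ lies outside $\QQ^M$ because the lower limit is positive. So $\|q\beta\|>0$ for all $q\ge1$, and $\beta$ is BA. Taking $M$-th roots gives the lower bound for $C_M^{1/M}$, and the upper bound is Dirichlet's theorem. \hfill$\Box$

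\section*{References}
\small
\begin{description}
\item Aliev, I. \& Gruber, P. M. (2006). Best simultaneous Diophantine approximations under a constraint on the denominator. {\em Contrib. Discrete Math.} {\bf 1}, 29--46.
\item Basalov, Y. (2018). On estimating the constant of simultaneous Diophantine approximation. arXiv:1804.05385.
\item Buys, P., Polak, S. \& Zuiddam, J. (2025). A group-theoretic approach to Shannon capacity of graphs and a limit theorem from lattice packings. arXiv:2506.14654.
\item Cassels, J. W. S. (1955). Simultaneous Diophantine approximation. {\em J. London Math. Soc.} {\bf 30}, 119--121.
\item Cassels, J. W. S. (1959). {\em An Introduction to the Geometry of Numbers}. Springer.
\item Cusick, T. W. (1980). Estimates for Diophantine approximation constants. {\em J. Number Theory} {\bf 12}.
\item Davenport, H. (1955). On a theorem of Furtw\"angler. {\em J. London Math. Soc.} {\bf 30}, 186--195.
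\item De Canditiis, D. \& Pensky, M. (2006). Simultaneous wavelet deconvolution in periodic setting. {\em Scand. J. Statist.} {\bf 33}, 293--306.
\item Furtw\"angler, P. (1927). \"Uber die simultane Approximation von Irrationalzahlen. {\em Math. Ann.} {\bf 96}, 169--175; second part, {\bf 99} (1928), 71--83.
\item Ingham, A. E. (1937). On the difference between consecutive primes. {\em Quart. J. Math.} {\bf 8}, 255--266.
\item Johnstone, I. M. \& Raimondo, M. (2004). Periodic boxcar deconvolution and Diophantine approximation. {\em Ann. Statist.} {\bf 32}, 1781--1804.
\item Kleinbock, D. \& Margulis, G. A. (1996). Bounded orbits of nonquasiunipotent flows on homogeneous spaces. {\em Amer. Math. Soc. Transl. (2)} {\bf 171}, 141--172.
\item Krass, S. (1985). Estimates for $n$-dimensional Diophantine approximation constants for $n\ge4$. {\em J. Number Theory} {\bf 20}, 172--176.
\item Lekkerkerker, C. G. (1961). A theorem on the distribution of lattices. {\em Indag. Math.} {\bf 23}, 197--210.
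\item Pensky, M. \& Sapatinas, T. (2011). Multichannel boxcar deconvolution with growing number of channels. arXiv:1102.2298.
\item Peres, Y. \& Schlag, W. (2010). Two Erd\H{o}s problems on lacunary sequences: chromatic number and Diophantine approximation. {\em Bull. London Math. Soc.} {\bf 42}, 295--300.
\item Schmidt, W. M. (1980). {\em Diophantine Approximation}. Lecture Notes in Mathematics {\bf 785}, Springer.
\item Spohn, W. G. (1968). Blichfeldt's theorem and simultaneous Diophantine approximation. {\em Amer. J. Math.} {\bf 90}, 885--894.
\end{description}

\end{document}
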